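# Cacti and Gaudin eigenlines

Claude

*Autonomous unpublished manuscript*

**Abstract.** Losev and Bonnafé have made two copies of the cactus group act on a Coxeter group $W$, compatibly with Kazhdan–Lusztig cells. For $W$ finite, with arbitrary positive weights, we show that the eigenlines of the Gaudin operators in $\mathbb CW$ extend to a covering of the real wonderful model, and that this action is its monodromy. For Weyl groups this was conjectured by Halacheva, Kamnitzer, Rybnikov and Weekes. We also prove an affine version, which applies to the quantum cohomology of the Springer resolution.

---

Let $(W,S)$ be a Coxeter system with a positive weight function $\varphi$, and let $\mathrm{Cact}_W$ be its cactus group. For a Weyl group with $\varphi$ constant, Losev [Los] used wall-crossing functors to make $\mathrm{Cact}_W\times\mathrm{Cact}_W$ act on the set $W$. Bonnafé [Bon] recovered this action from the Hecke algebra and extended it to other groups and weights, subject to four of Lusztig's conjectures.

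Since $\mathrm{Cact}_W$ is an equivariant fundamental group [DJS], one expects a natural covering space behind these permutations. Halacheva, Kamnitzer, Rybnikov and Weekes conjectured in the introduction of [HKRW] that, for Losev's action, this covering is formed by the eigenlines of Gaudin operators in $\mathbb CW$. They predicted a similar picture, possibly with an affine cactus group, for the quantum cohomology of symplectic resolutions. For symmetric groups, the spectrum and its monodromy are understood through Schur–Weyl duality and the Bethe ansatz [Whi, HKRW, BGW]. For dihedral groups the spectrum has been studied by direct computation [BG]. Here we prove the conjecture for all finite Coxeter groups and all weights, for both copies of the cactus group, and including the signs.

Suppose that $W$ is finite, with reflection representation $V$ and fundamental chamber $C$. Normalize the roots by $\langle\alpha,\alpha\rangle=2$, write $\alpha(x)=\langle\alpha,x\rangle$, and let $k_\alpha$ be the weight of the reflection $s_\alpha$. For $a\in V$ and regular $x,\xi\in V$, the *Gaudin operator* of [BR] acts on the basis $(\delta_w)$ of $\mathbb CW$ by

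$$D_a(x,\xi)\,\delta_w=\langle a,w\xi\rangle\,\delta_w-\sum_{\alpha>0}k_\alpha\frac{\alpha(a)}{\alpha(x)}\,\delta_{s_\alpha w}.$$

Let $\widehat V$ be the real wonderful model of $V$. Let $\tau_I$ be the generator of $\mathrm{Cact}_W$ attached to a connected subset $I\subset S$. In the Hecke algebra with real parameter $v>1$, put $U_I=T_{w_I}|T_{w_I}|^{-1}$. These objects are recalled in Section 1.

**Theorem A.—** *Let $W$ be finite and let $\varphi:S\to\mathbb R_{>0}$ be any weight function.*

*(a) The operators $D_a(x,\xi)$ have simple joint spectrum. Their eigenlines extend continuously to $\widehat V\times\widehat V$, where they form a $(W\times W)$-equivariant covering of degree $|W|$.*

*(b) Over $C\times C$ the eigenlines are spanned by continuous real unit vectors $e_w$, with $e_w(Rx,\xi)\to\delta_w$ as $R\to+\infty$. In this basis, the monodromy of $\tau_I$ in the variable $x$ (respectively $\xi$) is the limit, as $v\to+\infty$, of the matrix of left (respectively right) multiplication by $U_I$ in the basis $(T_w)$.*

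*(c) If Lusztig's Conjectures P1, P4, P8 and P9 hold for $W_I$, then, in the notation of [Bon], this monodromy is*

$$e_w\mapsto\eta^I_{R,w}\,e_{\rho_I^R(w)}\qquad\bigl(\text{respectively }\ e_w\mapsto\eta^I_{L,w}\,e_{\lambda_I^L(w)}\bigr).$$

Thus Bonnafé's action is the monodromy action whenever it is defined, for instance when $\varphi$ is constant. For a Weyl group with $\varphi$ constant it is Losev's action [Bon, Corollary 5.4]. Parts (a) and (b) assume no conjecture, and they yield an action by signed permutations for every Coxeter system with positive real weights (Corollary 5.3).

Now let $W$ be an irreducible affine Weyl group, generated by the reflections in the hyperplanes $\alpha(x)=n$, where $\alpha$ is a root and $n\in\mathbb Z$. Let $W_0$ be the finite Weyl group, $\mathfrak c$ its dominant chamber and $\bar w\in W_0$ the linear part of $w\in W$. Assume that the weight $k_\alpha$ of a reflection does not depend on $n$. For $\xi\in\mathfrak c$, define operators on $\mathbb CW_0$ by

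$$D^{\rm tr}_a(x)\,\delta_w=\langle a,w\xi\rangle\,\delta_w-\pi\sum_{\alpha>0}k_\alpha\,\alpha(a)\bigl(\cot\pi\alpha(x)+i\,\mathrm{sgn}(w^{-1}\alpha)\bigr)\,\delta_{s_\alpha w}.$$

For constant $k$ these are, up to adding scalars, the operators of quantum multiplication by divisors on the Springer resolution [BMO], with the quantum parameter in the compact torus.

**Theorem B.—** *The operators $D_a^{\rm tr}(x)$ have simple joint spectrum, and their eigenlines extend to a $W$-equivariant covering of $\widehat V$ of degree $|W_0|$. If $\xi$ is far enough from the walls of $\mathfrak c$, the sheets over the fundamental alcove can be labelled by $W_0$ so that the following holds. For $w=\bar w\,t$, with $t$ a translation far enough inside $\mathfrak c$, the monodromy of $\tau_I$ sends $\bar w$ to the linear part of $\tau_I\cdot w$.*

Here $\tau_I\cdot w$ is the action of Corollary 5.3. It equals Bonnafé's $\rho_I^R(w)$ when the latter is defined.

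**Commentary.—** The algebra generated by the Gaudin operators has, by Theorem A(a), a limit at every real boundary point, and this limit has simple spectrum. This is the sense in which we understand the algebras at the boundary. If $W$ is finite and irreducible, $\widehat V$ is a line bundle over the projective model used in [HKRW], and the covering can be restricted to the zero section. We prove that the extension is continuous, not that it is analytic. Theorem B sees the affine action only on elements far from the walls.

The proofs read one differential equation in two ways: as a Knizhnik–Zamolodchikov equation with $v=e^{\pi\kappa}$, and as an adiabatic Schrödinger equation when $\kappa\to\infty$. Combinatorial limits of KZ monodromy go back to Varchenko [Var], and Xu [Xu] suggested that Losev's action should come from a Stokes phenomenon. The element $U_I$ is an instance of Drinfeld's unitarization; see [KT], and [RW, DSP] for the relation between cacti and the asymptotic algebra.

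## 1. Notation

> **Set-up.** $(W,S)$ is a Coxeter system with $S$ finite, $\varphi:S\to\mathbb R_{>0}$ is a weight function, and $v>1$ is a real number. We write $\mathcal P$ for the set of $I\subset S$ such that $W_I$ is finite and irreducible, and $w_I$ for the longest element of $W_I$.

### 1.A. Hecke algebras and cacti

Let $\mathcal H$ be the complex Hecke algebra, with standard basis $(T_w)$ and relations $(T_s-v^{\varphi(s)})(T_s+v^{-\varphi(s)})=0$. We declare the standard basis orthonormal. Multiplication by $T_w$, on either side, is then adjoint to multiplication by $T_{w^{-1}}$.

The group $\mathrm{Cact}_W$ has generators $\tau_I$ for $I\in\mathcal P$. The relations are $\tau_I^2=1$, together with

$$\tau_I\tau_J=\tau_J\tau_I\ \text{ if }W_{I\cup J}=W_I\times W_J,\qquad \tau_J\tau_I\tau_J=\tau_{w_JIw_J}\ \text{ if }I\subset J.$$

The element $T_{w_I}$ is invertible and self-adjoint. Its sign $U_I=T_{w_I}|T_{w_I}|^{-1}$ is a real polynomial in $T_{w_I}$ and a unitary involution. Since $T_{w_J}^2$ is central in the parabolic subalgebra $\mathcal H_J$, conjugation by $U_J$ and by $T_{w_J}$ agree on $\mathcal H_J$. Hence the $U_I$ satisfy the cactus relations.

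### 1.B. Cells

Assume, in this subsection, that P1, P4, P8 and P9 of [Lus, §14.2] hold for $W_I$, and let $(C_w)$ be the Kazhdan–Lusztig basis. We use the theorem of Mathas and Lusztig in the form of [Bon, Theorem 4.2]. It provides involutions $\rho_I,\lambda_I$ of $W_I$ preserving each two-sided cell, signs $\eta_w^I$, and a real number $n_{\mathbf c}$ for each two-sided cell $\mathbf c$ of $W_I$, such that for $w\in\mathbf c$

$$v^{n_{\mathbf c}}T_{w_I}C_w\equiv\eta^I_wC_{\rho_I(w)},\qquad v^{n_{\mathbf c}}C_wT_{w_I}\equiv\eta^I_wC_{\lambda_I(w)} \tag{1.1}$$

modulo the span of the $C_y$ with $y<_{LR}\mathbf c$.

If $u\in W_I$ and $y$ is minimal in $W_Iy$, one puts $\rho_I^R(uy)=\rho_I(u)y$ and $\eta^I_{R,uy}=\eta^I_u$. The maps $\lambda_I^L$ and $\eta^I_L$ are defined symmetrically. In Bonnafé's action, $(\tau_I,1)$ acts by $\lambda_I^L$ and $(1,\tau_I)$ by $\rho_I^R$.

### 1.C. Blow-ups

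Let $W$ be finite or affine, acting on the Euclidean space $V$ with fundamental chamber or alcove $C$. For $s\in S$, let $\alpha_s$ be the linear part of the corresponding simple root.

The manifold $\widehat V$ is obtained by blowing up, in order of increasing dimension, those intersections of mirrors whose pointwise stabilizer is irreducible [DP]. The complement of $V^{\rm reg}$ in $\widehat V$ is a normal crossing divisor. Locally, the equation of each mirror is a unit times a monomial.

For $I\in\mathcal P$, choose a point $x^I$ in the relative interior of the face of $\overline C$ fixed by $W_I$. Let $r_I$ be the sum of the positive roots of $W_I$, viewed as vectors, and put

$$x_I(u)=x^I+u\,r_I.$$

Then $x_I(u)\in C$ for small $u>0$, and $w_Ix_I(u)=x_I(-u)$. This arc lifts to $\widehat V$ and crosses the boundary at a point $q_I$ fixed by $w_I$.

The equivariant fundamental group of $\widehat V$ is $\mathrm{Cact}_W$, and $\tau_I$ is represented by this crossing [DJS]. So the monodromy of $\tau_I$ on an equivariant covering is found by following the sheets from $C$ to $q_I$ and applying $w_I$.

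## 2. Preliminaries

> **Hypothesis.** In this section $M$ is a real analytic manifold, $M^\circ$ is the complement of a normal crossing divisor, and $E$ is a finite-dimensional Hermitian space. We are given an analytic $1$-form $\omega$ on $M^\circ$, with values in the Hermitian operators on $E$, such that:
>
> (H1) $d\omega=0$ and $\omega\wedge\omega=0$.
>
> (H2) At each point, the commuting operators $\omega(X)$ have simple joint spectrum.
>
> (H3) In local coordinates in which the divisor is $u_1\cdots u_r=0$, we have $\omega=\sum_\nu A_\nu\,du_\nu/u_\nu+B$, with the $A_\nu$ constant and $B$ analytic.

The $A_\nu$ are Hermitian, and they commute by (H1). On a simply connected open subset of $M^\circ$ we can write $\omega=\sum_j\theta_jP_j$. Here the $P_j$ are analytic orthogonal projections of rank one, and the $\theta_j$ are real $1$-forms. By (H2), $\theta_j-\theta_l$ vanishes nowhere if $j\ne l$.

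For $\kappa>0$, consider the system

$$d\psi=i\kappa\,\omega\,\psi. \tag{2.1}$$

It is integrable by (H1), and inner products of solutions are constant.

The next lemma is a form of the adiabatic theorem. Relation (2.2) in its proof is familiar from the Darboux–Egoroff equations. It removes any need for a spectral gap in the direction of the path.

**Lemma 2.1.** *Let $\gamma$ be a piecewise smooth path, defined on an open interval and contained in a simply connected open subset of $M^\circ$. Assume that $P_j$ has finite total variation along $\gamma$. Then the oscillation of $\|P_j\psi\|^2$ along $\gamma$ tends to $0$ as $\kappa\to\infty$, uniformly over the solutions $\psi$ of (2.1) of norm one.*

*Proof.* Let $l\ne j$. Multiply the equation $d\omega=0$ by $P_j$ on the left and by $P_l$ on the right. Using $P_j\,dP_l=-dP_j\,P_l$, we obtain $(\theta_j-\theta_l)\wedge P_j\,dP_j\,P_l=0$. Hence

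$$P_j\,dP_j\,P_l=(\theta_j-\theta_l)\,B_{jl} \tag{2.2}$$

for a smooth function $B_{jl}=P_jB_{jl}P_l$. Since $P_j$ commutes with $\omega$,

$$d\|P_j\psi\|^2=\langle dP_j\,\psi,\psi\rangle=2\,\mathrm{Re}\sum_{l\ne j}(\theta_j-\theta_l)\langle B_{jl}\psi,\psi\rangle .$$

On the other hand,

$$d\langle B_{jl}\psi,\psi\rangle=i\kappa\,(\theta_l-\theta_j)\langle B_{jl}\psi,\psi\rangle+\langle dB_{jl}\,\psi,\psi\rangle .$$

So the oscillation of $\|P_j\psi\|^2$ on any fixed compact part of $\gamma$ is $O(1/\kappa)$. On the two remaining ends it is bounded by the variation of $P_j$ there, which can be made arbitrarily small. ∎

**Lemma 2.2.** *Let $\gamma$ be an analytic arc in $M$ with $\gamma(t)\in M^\circ$ for $t\neq0$. Then the projections $P_j(\gamma(t))$ extend analytically through $t=0$.*

*Proof.* In a chart, choose a constant vector field $X$ such that $\omega(X)$ has simple spectrum at some point of the arc. Its discriminant is meromorphic in $t$, so the spectrum is simple for all small $t\ne0$. For large $N$, the Hermitian family $t^N\omega(X)(\gamma(t))$ is analytic. Rellich's theorem [Kat, Chapter II, Theorem 6.1] gives the result. ∎

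**Proposition 2.3.** *The eigenlines of $\omega$ extend continuously to $M$, and form a covering of degree $\dim E$.*

*Proof.* Let $q$ be a point of the divisor. Take a small coordinate box centred at $q$, and let $O$ be one of the open orthants of $M^\circ$ in this box. We first show that $P_j$ has a limit at $q$ within $O$.

Fix $p_0\in O$. Let $\psi_\kappa$ be a solution on $O$ of norm one with $\psi_\kappa(p_0)\in\mathrm{Im}\,P_j(p_0)$. Put

$$f_\kappa=\prod_\nu|u_\nu|^{-i\kappa A_\nu}\,\psi_\kappa .$$

The prefactor is unitary and $B$ is bounded. So, for fixed $\kappa$, the differential of $f_\kappa$ is bounded on the convex set $O$. Therefore $f_\kappa$ has a limit $f_\kappa(q)$, of norm one.

Let $P$ be any limit value of $P_j$ at $q$. The graph of $P_j$ is a connected component of the semianalytic set of pairs $(p,P')$, with $p\in O$ and $P'$ an orthogonal projection of rank one commuting with $\omega$ at $p$. So this graph is semianalytic. By the curve selection lemma [Łoj], it contains an analytic arc ending at $(q,P)$. Join the initial point of the corresponding arc in $O$ to $p_0$. The projection $P_j$ has finite variation on the resulting path, so by Lemma 2.1

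$$\sup\|(1-P_j)\psi_\kappa\|\longrightarrow0\qquad(\kappa\to\infty),$$

the supremum being taken along the path.

The operator $\omega(u_\nu\partial_\nu)$ commutes with $P_j$ and tends to $A_\nu$ at $q$. Hence $P$ commutes with every $A_\nu$, and $\|(1-P)f_\kappa\|=\|(1-P)\psi_\kappa\|$. Passing to the end of the path, we get

$$\|(1-P)f_\kappa(q)\|\longrightarrow0\qquad(\kappa\to\infty).$$

The unit vectors $f_\kappa(q)$ do not depend on the arc, and $P$ has rank one. So there is only one limit value $P$.

The same argument applies at every boundary point of $O$ in the box, so $P_j$ extends continuously to these points. The limits are mutually orthogonal projections of rank one.

Finally, any two orthants at $q$ are joined by an analytic arc through $q$. Indeed, take $u_\nu=\pm t$ for the coordinates whose signs differ, and $u_\nu=\pm t^2$ for the other $\nu\le r$. By Lemma 2.2, the two orthants give the same set of limit lines. ∎

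## 3. Gaudin operators

> **Hypothesis.** In this section and the next, $W$ is finite or is as in Theorem B. In the finite case we put $W_0=W$, $\bar w=w$ and $\mathfrak c=C$. We fix $\xi\in\mathfrak c$. The group $W$ acts on $E=\mathbb CW_0$ through left multiplication by $\bar w$, and the basis $(\delta_w)$ is orthonormal. We denote by $\omega$ the $1$-form $a\mapsto D_a$ in the finite case and $a\mapsto D_a^{\rm tr}$ in the affine case.

**Lemma 3.1.** *The form $\omega$ is $W$-equivariant and satisfies* (H1), (H2) *and* (H3) *on $\widehat V$.*

*Proof.* The formulas show that $\omega$ is Hermitian and equivariant. It is a sum of constant operators multiplied by constant $1$-forms and by the forms $d\log\alpha$ or $d\log\sin\pi\alpha$. So it is closed, and (H3) follows from §1.C.

Consider the graded Hecke algebra $\mathrm{Sym}(V)\otimes\mathbb CW_0$, with relations $s\cdot a-s(a)\cdot s=c_\alpha\alpha(a)$ for simple reflections $s=s_\alpha$ of $W_0$. Take $c_\alpha=0$ in the finite case and $c_\alpha=2\pi ik_\alpha$ in the affine case. The space $E$ is its principal series module of parameter $\xi$:

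$$a\cdot\delta_w=\langle a,w\xi\rangle\delta_w+\sum_{\alpha>0,\ w^{-1}\alpha<0}c_\alpha\,\alpha(a)\,\delta_{s_\alpha w}.$$

In these terms, with $q^\alpha=e^{2\pi i\alpha(x)}$,

$$D_a=a-\sum_{\alpha>0}k_\alpha\frac{\alpha(a)}{\alpha(x)}s_\alpha,\qquad D_a^{\rm tr}=a+\sum_{\alpha>0}c_\alpha\,\alpha(a)\frac{q^\alpha}{1-q^\alpha}\,s_\alpha. \tag{3.1}$$

These are the Hamiltonians of the rational and affine KZ connections, and they commute [Che, BR]. This proves (H1).

The module $E$ is simple, because $\xi$ is real and regular while $c_\alpha$ is purely imaginary [KR]. Put $\mathbf 1=\sum_w\delta_w$ and $E_d=\mathrm{Sym}^{\le d}(V)\cdot\mathbf 1$. Then the spaces $E_d$ are $W_0$-stable and exhaust $E$. By (3.1), $\omega(a)f\equiv a\cdot f$ modulo $E_d$ for $f\in E_d$. By induction on $d$, the vector $\mathbf 1$ is cyclic for the operators $\omega(a)$. Commuting Hermitian operators with a cyclic vector have simple joint spectrum, which is (H2). ∎

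With Proposition 2.3, this proves the first sentence of Theorem B.

In the finite case we also let $\xi$ vary. For $b\in V$, put

$$D'_b(x,\xi)\,\delta_w=\langle x,wb\rangle\,\delta_w-\sum_{\alpha>0}k_\alpha\frac{\alpha(b)}{\alpha(\xi)}\,\delta_{ws_\alpha}.$$

The symmetry $(x,\xi,\delta_w)\mapsto(\xi,x,\delta_{w^{-1}})$ exchanges $D$ and $D'$, so the $D'_b$ commute with each other. Moreover,

$$[D_a,D'_b]\,\delta_w=\sum_{\alpha>0}k_\alpha\langle\alpha,b\rangle\langle a,w\alpha\rangle\,\delta_{ws_\alpha}-\sum_{\beta>0}k_\beta\langle\beta,a\rangle\langle\beta,wb\rangle\,\delta_{s_\beta w}=0,$$

as one sees by putting $\beta=\pm w\alpha$.

The form $(a,b)\mapsto D_a+D'_b$ is closed, since its diagonal entries are $d\langle x,w\xi\rangle$. It is equivariant for the action $\delta_w\mapsto\delta_{gwh^{-1}}$ of $(g,h)\in W\times W$, and it satisfies (H1), (H2) and (H3) on $\widehat V\times\widehat V$. Its eigenlines are those of the $D_a$. Proposition 2.3 now gives **Theorem A(a)**.

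As $R\to\infty$, the operators $D_a(Rx,\xi)$ tend to diagonal operators with simple joint spectrum, locally uniformly in $(x,\xi)\in C\times C$. Since $C\times C$ is convex and the $D_a$ are real, the vectors $e_w$ of Theorem A(b) exist and are unique.

We have $D_a(x,R\xi)=R\,D_a(Rx,\xi)$, so $e_w(Rx,\xi)=e_w(x,R\xi)$. The symmetry above therefore exchanges $e_w$ and $e_{w^{-1}}$. The anti-automorphism $T_w\mapsto T_{w^{-1}}$ fixes $U_I$. So it suffices to prove Theorem A(b) in the variable $x$.

## 4. Action of the longest element

Let $\kappa>0$ and put $v=e^{\pi\kappa}$. Let $\mathcal S$ be the Hermitian space of solutions of (2.1) on $C$.

For any Weyl chamber $\mathfrak d$ of $W_0$, the form $\omega$ is holomorphic on the convex tube $V+i\mathfrak d$. A solution $\psi\in\mathcal S$ extends to this tube, and then to those points of its closure where $\omega$ has no pole. Using this extension, define $\psi^{\mathfrak d,w}\in\mathcal S$ for $w\in W$ by

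$$\psi^{\mathfrak d,w}(x)=\bar w\,\psi(w^{-1}x)\qquad(x\in C).$$

For $s\in S$, put $T_s\psi=\psi^{\mathfrak d,s}$, where $\mathfrak d$ is any chamber on which $\alpha_s>0$. The choice does not matter, because near a generic point of the wall there is only one pole to avoid.

The formula defining $\psi^{\mathfrak d,w}$ also gives its extension to $V+i\bar w\mathfrak d$. Consequently

$$T_s\,\psi^{\mathfrak d,w}=\psi^{\mathfrak d,sw}\qquad\text{if }\alpha_s>0\text{ on }\bar w\mathfrak d. \tag{4.1}$$

For $I\in\mathcal P$, let $\Omega_I=\sum_t\varphi(t)\,\bar t$, where $t$ runs over the reflections of $W_I$ and $\varphi(t)$ is the weight of $t$. This operator on $E$ is Hermitian and commutes with $\bar w_I$.

**Lemma 4.1.** *The operators $T_s$ are Hermitian and make $\mathcal S$ an $\mathcal H$-module. For $I\in\mathcal P$, the formula*

$$\beta_I(\psi)=\lim_{u\to0^+}u^{i\kappa\Omega_I}\,\psi(x_I(u))$$

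*defines a unitary map $\mathcal S\to E$. It transforms $T_{w_I}$ into $\bar w_I\,v^{\Omega_I}$, and $U_I$ into $\bar w_I$.*

*Proof.* Let $J\subset S$ generate a finite group, and choose $\mathfrak d$ on which all the $\alpha_s$, $s\in J$, are positive. By (4.1), we have $T_{s_1}\cdots T_{s_r}\psi=\psi^{\mathfrak d,w}$ for every reduced expression $w=s_1\cdots s_r$ in $W_J$. This proves the braid relations.

Along $x_I(u)$, equation (2.1) becomes

$$\frac{d\psi}{du}=i\kappa\Bigl(-\frac{\Omega_I}{u}+B(u)\Bigr)\psi,$$

with $B$ holomorphic near $0$. The eigenvalues of the residue are purely imaginary. So there is a unique fundamental solution $G(u)u^{-i\kappa\Omega_I}$ with $G$ holomorphic and $G(0)=1$. By equivariance and uniqueness, $\bar w_IG(-u)\bar w_I=G(u)$. We have

$$\psi(x_I(u))=G(u)\,u^{-i\kappa\Omega_I}\beta_I(\psi),$$

and letting $u\to0^+$ shows that $\beta_I$ is unitary.

Take for $\mathfrak d$ a chamber whose closure contains $r_I$. The half-circle $x_I(e^{i\vartheta}u)$, $0\le\vartheta\le\pi$, lies in the closed tube and meets no pole. Hence

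$$(T_{w_I}\psi)(x_I(u))=\bar w_I\,G(-u)\,(e^{i\pi}u)^{-i\kappa\Omega_I}\beta_I(\psi)=G(u)\,u^{-i\kappa\Omega_I}\,\bar w_I\,v^{\Omega_I}\beta_I(\psi).$$

For $I=\{s\}$, this shows that $T_s$ is Hermitian with eigenvalues $v^{\varphi(s)}$ and $-v^{-\varphi(s)}$. So $\mathcal S$ is an $\mathcal H$-module. Finally, the sign of the Hermitian operator $\bar w_Iv^{\Omega_I}$ is $\bar w_I$. ∎

Let $\ell_j(x)$ be the eigenlines over $C$, and let $\tau_I(j)$ denote the monodromy permutation. Fix $x_0\in C$, and let $\tilde\psi_j\in\mathcal S$ be a solution of norm one with $\tilde\psi_j(x_0)\in\ell_j(x_0)$.

**Proposition 4.2.** *As $\kappa\to\infty$, we have $|\langle U_I\tilde\psi_j,\tilde\psi_{\tau_I(j)}\rangle|\to1$.*

*Proof.* Join $x_0$ to $q_I$ by a path in $C$ which ends along $x_I(u)$. By Lemma 2.2, we may apply Lemma 2.1 to this path. So the distance from $\tilde\psi_j$ to $\ell_j$ tends to $0$, uniformly along it.

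The limit line $\ell_j(q_I)$ is stable under the residue $\Omega_I$. Hence the distance from $\beta_I(\tilde\psi_j)$ to $\ell_j(q_I)$ tends to $0$. By definition $\bar w_I\ell_j(q_I)=\ell_{\tau_I(j)}(q_I)$, and Lemma 4.1 completes the proof. ∎

## 5. Action of the cactus group

In §5.A and §5.B the group $W$ is finite.

### 5.A. The standard basis

We must find the basis $(T_w)$ inside $\mathcal S$.

**Lemma 5.1.** *For each $\kappa>0$ there is an orthonormal basis $(\psi_w)_{w\in W}$ of $\mathcal S$ such that*

$$\lim_{R\to\infty}e^{-i\kappa R\langle x,w\xi\rangle}\psi_w(Rx)=\delta_w\qquad(x\in C).$$

*The map $T_w\mapsto\psi_w$ is an isomorphism of left $\mathcal H$-modules.*

*Proof.* Put $\psi=e^{i\kappa\langle x,\xi\rangle}f$. Equation (2.1) becomes

$$df=i\kappa\,(\omega-d\langle x,\xi\rangle)f.$$

Since $s_\alpha\xi-\xi=-\alpha(\xi)\alpha$, the function

$$f_0(x)=\delta_1-\sum_{\alpha>0}\frac{k_\alpha}{\alpha(x)\alpha(\xi)}\,\delta_{s_\alpha}$$

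solves this equation up to an error $O(|x|^{-2})$. This holds on every closed cone of $V_{\mathbb C}$ that meets the mirrors only at $0$.

Fix $r\in C$. Along the ray $x=iRr$, the equation reads

$$\frac{df}{dR}=\Bigl(N-\frac{i\kappa}{R}\sum_{\alpha>0}k_\alpha s_\alpha\Bigr)f,\qquad N=\mathrm{diag}\bigl(\kappa\langle r,\xi-w\xi\rangle\bigr)\ge0 .$$

The second operator in the parentheses is skew-Hermitian. So propagation towards smaller $R$ does not increase norms. Variation of constants, starting from $R=\infty$, gives a solution with $f-f_0=O(1/R)$ on this ray. Extend it to a solution on $V+iC$.

Let $x\in V^{\rm reg}$, and follow the segment $R((1-t)ir+tx)$ for $0\le t\le1$. In the differential equation in $t$:

- the diagonal terms have real parts $\kappa R\langle r,w\xi-\xi\rangle\le0$;
- the reflection terms are bounded independently of $R$;
- the error coming from $f_0$ is $O(1/R)$.

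By Gronwall's inequality, $f(Rx)=\delta_1+O(1/R)$.

Put $\psi_w=\psi^{C,w}$. These solutions have the stated asymptotics. They are orthonormal because inner products are constant on $C$. By (4.1), $T_s\psi_w=\psi_{sw}$ whenever $sw>w$, so $\psi_w=T_w\psi_1$. ∎

### 5.B. Proof of Theorem A(b)

Fix $I\in\mathcal P$, and put $x_0=x_I(u_0)$ with $u_0>0$ small. Let $\gamma$ be the path that comes in from infinity along the ray through $x_0$ and then follows $x_I(u)$ to $q_I$.

The vector $e_w$ is analytic in $1/R$ at the first end of $\gamma$. It is analytic in $u$ at the other end, by Lemma 2.2. So it has finite variation along $\gamma$. Denote its limit at $q_I$ by $\hat e_w$. Then $\Omega_I\hat e_w=m_w\hat e_w$ for some real number $m_w$.

Let $P_w$ and $\theta_w$ be the corresponding projection and eigenform. On the ray we have $e_w=\delta_w+O(1/R)$, and the reflection terms have zero diagonal. Hence $\theta_w=(\langle x_0,w\xi\rangle+O(R^{-2}))\,dR$ there. Near $q_I$ we have $\theta_w=(-m_w/u+O(1))\,du$. So $\theta_w$ has a primitive $F_w$ on $\gamma$ such that

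$$F_w-R\langle x_0,w\xi\rangle\to0\quad(R\to\infty),\qquad F_w+m_w\log u\to b_w\quad(u\to0),$$

for some real number $b_w$ independent of $\kappa$.

By Lemmas 2.1 and 5.1, $\|(1-P_w)\psi_w\|\to0$ uniformly on $\gamma$ as $\kappa\to\infty$. Put $g=e^{-i\kappa F_w}\langle\psi_w,e_w\rangle$. This function tends to $1$ at the first end of $\gamma$. Since $e_w$ is a real unit vector, $de_w$ is orthogonal to $e_w$, and therefore

$$|dg|=|\langle\psi_w,de_w\rangle|\le\|(1-P_w)\psi_w\|\,\|de_w\|.$$

It follows that $\psi_w=e^{i\kappa F_w}e_w+o(1)$, uniformly on $\gamma$. Thus

$$\beta_I(\psi_w)=e^{i\kappa b_w}\hat e_w+o(1)\qquad(\kappa\to\infty).$$

Suppose that the monodromy of $\tau_I$ sends $e_w$ to $\varepsilon e_{w'}$, with $\varepsilon=\pm1$. This means that $w_I\hat e_w=\varepsilon\hat e_{w'}$. Lemmas 4.1 and 5.1 now give

$$U_IT_w=\varepsilon\,e^{i\kappa(b_w-b_{w'})}\,T_{w'}+o(1).$$

The left-hand side has real coefficients for every $\kappa$, which forces $b_w=b_{w'}$. Hence $U_IT_w\to\varepsilon T_{w'}$. ∎

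### 5.C. Comparison with cells

From now until the end of this section, $(W,S,\varphi)$ is arbitrary. The following lemma proves **Theorem A(c)**.

**Lemma 5.2.** *Let $I\in\mathcal P$, and assume P1, P4, P8 and P9 for $W_I$. Then, for every $w\in W$, as $v\to\infty$,*

$$U_IT_w\to\eta^I_{R,w}T_{\rho^R_I(w)}\qquad\text{and}\qquad T_wU_I\to\eta^I_{L,w}T_{\lambda^L_I(w)}.$$

*Proof.* The two statements are symmetric, so we prove the first. If $u\in W_I$ and $y$ is minimal in $W_Iy$, then $T_{uy}=T_uT_y$. We may therefore suppose that $w\in W_I$. Let $\mathbf c$ be its two-sided cell in $W_I$.

By (1.1), $v^{n_{\mathbf c}}T_{w_I}$ acts on the cell subquotient by a signed permutation matrix whose underlying permutation is an involution. The square of this matrix is diagonal with entries $\pm1$. It is the identity, because $T_{w_I}^2$ has positive eigenvalues. So $U_I$ acts on the subquotient by the same matrix:

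$$U_IC_w=\eta^I_wC_{\rho_I(w)}+\sum_{y<_{LR}\mathbf c}z_y\,C_y .$$

As $v\to\infty$, we have $C_y\to T_y$ for each $y\in W_I$. Also $\|U_IC_w\|=\|C_w\|\to1$. Hence $1+\sum_y|z_y|^2\to1$, and every $z_y$ tends to $0$. ∎

For $I\in\mathcal P$ and $\chi\in\mathrm{Irr}\,W_I$, put $m_\chi(\varphi)=\sum_t\varphi(t)\chi(t)/\chi(1)$, the sum being over the reflections of $W_I$. This is a linear function of $\varphi$.

**Corollary 5.3.** *Let $(W,S)$ be any Coxeter system of finite rank with positive real weights.*

*(a) As $v\to\infty$, left and right multiplication by the $U_I$ converge to signed permutations of the standard basis. These define an action of $\mathrm{Cact}_W\times\mathrm{Cact}_W$. When the action of* [Bon] *is defined, the two agree, signs included.*

*(b) This action depends only on the facet containing $\varphi$ of the finite hyperplane arrangement given by the equations $m_\chi=m_{\chi'}$, for $I\in\mathcal P$ and $\chi,\chi'\in\mathrm{Irr}\,W_I$.*

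*Proof.* (a) Convergence follows from Theorem A(b) for $W_I$, applied coset by coset. The relations of §1.A pass to the limit, and left and right multiplication commute. The last assertion is Lemma 5.2.

(b) By Lemmas 4.1 and 5.1, the eigenvalues of $T_{w_I}^2$ are the $v^{2m_\chi}$. Fix a facet. Lagrange interpolation writes each matrix entry of $U_I$ as a quotient of two finite sums $\sum_lc_l\,v^{l(\varphi)}$. In each sum the $c_l$ are nonzero constants and the $l$ are distinct linear functions on the facet. The denominator is a product of differences $v^{2m_\chi}-v^{2m_{\chi'}}$, so it has the same dominant exponent $l_0$ throughout the facet.

The entry is bounded as $v\to\infty$. So every exponent $l$ of the numerator satisfies $l\le l_0$ at generic points of the facet, and hence at all its points. The facet is a relatively open cone, so either $l=l_0$ or $l<l_0$ everywhere on it. The limit is therefore constant on the facet. ∎

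We write $\tau_I\cdot w$ for the permutation coming from left multiplication. Part (a) also shows that the sign maps composed in [Bon, §5] do not depend on the chosen word in the generators; compare [RW, DSP].

## 6. Affine Weyl groups

We now finish the proof of Theorem B, using the notation of Sections 3 and 4. Fix $x_0\in C$ and $r\in\mathfrak c$, and put $\epsilon=1/(4|W_0|)$. Call a nonzero vector *close to $\delta_w$* if it has the form $z\delta_w+f$, with $f\perp\delta_w$ and $\|f\|\le\epsilon|z|$.

*First step: a solution on the tube.* Let $q_1,\dots,q_n$ be the functions $q^\alpha$ for the simple roots of $W_0$. By (3.1), system (2.1) has only logarithmic poles along the coordinate hyperplanes in the polydisc $|q_j|<1$. Its residues at the origin are triangular. The $j$-th residue has eigenvalues $\kappa\langle\varpi_j,w\xi\rangle/2\pi$, where $\varpi_j$ is the $j$-th fundamental coweight.

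For each $j$, the vector $\delta_1$ is an eigenvector for the largest of these eigenvalues. So the Frobenius recursion with this exponent meets no resonance, and it gives a solution

$$\psi(x)=e^{i\kappa\langle x,\xi\rangle}\bigl(\delta_1+O(q)\bigr)$$

on $V+i\mathfrak c$. The second factor is holomorphic on the polydisc.

Put $\psi_w=\psi^{\mathfrak c,w}$ for $w\in W$. If $t$ is a translation, then

$$\psi_{wt}=e^{-i\kappa\langle t,\xi\rangle}\psi_w. \tag{6.1}$$

*Second step: the labelling.* Consider the half-lines $w^{-1}x_0+i\sigma r$, where $w\in W_0$ and $\sigma\ge0$. On them, $D_r^{\rm tr}$ differs from $\mathrm{diag}(\langle r,y\xi\rangle)_{y\in W_0}$ by an operator of norm at most $K$, with $K$ independent of $\xi$. The equation along such a half-line is $d\psi/d\sigma=-\kappa D_r^{\rm tr}\psi$. Put

$$g=\min_{y\ne1}\langle r,\xi-y\xi\rangle .$$

This number is large when $\xi$ is far from the walls.

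Write $\psi=z\delta_1+f$ with $f\perp\delta_1$. At a point where $\|f\|=\epsilon|z|$, we have

$$-\frac{d}{d\sigma}\log\frac{\|f\|}{|z|}\le\kappa\bigl(-g+K(2+\epsilon+\epsilon^{-1})\bigr),$$

which is negative when $g$ is large. Since $\psi$ is close to $\delta_1$ for large $\sigma$, it remains so down to $\sigma=0$. Thus $\psi_w(x_0)$ is close to $\delta_w$, for every $w\in W_0$ and *every* $\kappa>0$. In particular $(\psi_w)_{w\in W_0}$ is a basis of $\mathcal S$.

After enlarging $g$ if necessary, the largest eigenvalue of $D^{\rm tr}_{wr}(x_0)$ is simple and has an eigenvector close to $\delta_w$. This vector spans a joint eigenline, which we label by $w$.

*Third step: orthogonality.* Fix a translation $t_0\in\mathfrak c$. Restrict $\kappa$ to the values for which $\kappa\langle t_0,\xi-w\xi\rangle\notin2\pi\mathbb Z$ for all $w\ne1$ in $W_0$. This excludes only a discrete set.

Give $\mathcal S$ a second inner product by declaring $(\psi_w)_{w\in W_0}$ orthonormal. By (6.1), for $w\in W$ and $s\in S$ the vectors $\psi_w$ and $\psi_{sw}$ are orthonormal for this product. By (4.1) and the quadratic relation, $T_s$ acts on their span by a real symmetric matrix. So $T_s$ is Hermitian for both inner products, and the operator relating the two commutes with $\mathcal H$.

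Translation by $t_0$ through the tube $V+i\mathfrak c$ is, by (4.1), a product of operators $T_s^{\pm1}$. It is also a local monodromy at $q=0$, so its eigenvalues are the $e^{i\kappa\langle t_0,w\xi\rangle}$. By our choice of $\kappa$, the line $\mathbb C\psi_1$ is one of its eigenspaces. The operator relating the two inner products preserves this line. Since $\psi_1$ generates $\mathcal S$, that operator is a scalar. After rescaling $\psi$, the basis $(\psi_w)_{w\in W_0}$ is orthonormal for the original inner product.

*Fourth step: the monodromy.* Let $I\in\mathcal P$, and let $w=\bar w t$ with $t$ far inside $\mathfrak c$. For $y\in W_Iw$ and $s\in I$, we have $sy>y$ if and only if $\alpha_s>0$ on $\bar y\mathfrak c$.

Take for $y$ the minimal element of $W_Iw$. Then (4.1) gives $\psi_{uy}=T_u\psi_y$ for all $u\in W_I$. By Corollary 5.3(a),

$$U_I\psi_w=\pm\psi_{\tau_I\cdot w}+o(1)\qquad(\kappa\to\infty).$$

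By the second step, for each $z\in W_0$ the lines $\mathbb C\psi_z$ and $\mathbb C\tilde\psi_z$ make an angle of at most $2\epsilon$. Compare the last formula with Proposition 4.2, using (6.1). The lines spanned by $\tilde\psi_{\tau_I(\bar w)}$ and $\tilde\psi_{\overline{\tau_I\cdot w}}$ make an angle of at most $4\epsilon+o(1)$, which is less than $\pi/2$. These lines are either equal or orthogonal. Hence $\tau_I(\bar w)=\overline{\tau_I\cdot w}$. ∎

## 7. Examples

For $W=\{1,s\}$ with weight $k$, the Gaudin operator is

$$\begin{pmatrix}\xi&-k/x\\-k/x&-\xi\end{pmatrix}.$$

As $x$ decreases from $+\infty$ to $0$, the vector $e_1$ moves from $\delta_1$ to $(\delta_1-\delta_s)/\sqrt2$, and $e_s$ moves from $\delta_s$ to $(\delta_1+\delta_s)/\sqrt2$. So $\tau_s$ sends $e_1$ to $-e_1$ and fixes $e_s$. In the Hecke algebra, $T_s$ has a negative eigenvalue on $1-v^{-k}T_s$ and a positive one on $T_s+v^{-k}$. Letting $v\to\infty$ gives the same two signs.

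For a dihedral group of order at least $6$, with $S=\{s,t\}$, the only possible wall in Corollary 5.3(b) is $\varphi(s)=\varphi(t)$. Its facets are the cases distinguished in [Bon, §6], and by Theorem A the formulas given there describe how the eigenlines cross the origin. For example, let $\varphi$ be constant and let $\sigma$ be the automorphism exchanging $s$ and $t$. Then the monodromy of $\tau_S$ in the variable $x$ sends $e_w$ to $-e_{w_0\sigma(w)}$ for all $w\ne1,w_0$.
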